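\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Nm}{{\mathcal N}}
\newcommand{\Oc}{{\mathcal O}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\e}{\varepsilon}
\newcommand{\xg}{{\bf x}}
\newcommand{\yg}{{\bf y}}
\newcommand{\Xg}{{\bf X}}
\newcommand{\cg}{{\bf c}}
\newcommand{\bg}{{\bf b}}
\newcommand{\eg}{{\bf e}}
\numberwithin{equation}{section}

\title{Pencils of norm form equations: the optimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

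\begin{document}
\maketitle

\noindent{\bf Abstract.} Amoroso, Masser and Zannier recently showed that, for large $t$, the integer solutions of a parametric norm form equation $\Nm_t(\xg)=q$ in a linear space $W_t$ are effectively bounded by $t^C|q|^c$. They assume a full set of functional units, odd degree, and the absence of intermediate fields. We replace these hypotheses by a weaker local condition at infinity and the necessary non-degeneracy of $W$, and we obtain the best possible exponent $c$, up to an arbitrary $\e$. For Galois group $S_d$ and $3\le\dim W<d$ it is $1/(d-\dim W)$. The bounds are effective and uniform in the coefficients of the pencil. We also treat arbitrary subvarieties $W$, and show that for small $q$ the solutions come from functional ones. The main tool is an effective Subspace Theorem for values of algebraic Laurent series.

\smallskip
\noindent{\tt 2020 MSC codes: 11D57, 11J87, 11J68.}

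\section{Introduction}

Throughout, $F=\Q(T)$, and $K=F(\xi)$ is generated by a root of a monic irreducible $P\in\Z[T][X]$ of degree $d\ge2$. As algebraic closure of $F$ we take the field $\Omega$ of algebraic Puiseux series in $1/T$ with coefficients in $\Qb\subset\C$. A series $f\in\Omega$ converges at large positive $t$, and $f_t$ denotes its value. Let $\xi_1,\ldots,\xi_d\in\Omega$ be the roots of $P$. We identify $\xg\in F^d$ with $x_0+x_1\xi+\cdots+x_{d-1}\xi^{d-1}\in K$, so that the embeddings $\sigma_j\colon\xi\mapsto\xi_j$ become linear forms. Their product is the norm form $\Nm$. We study
\begin{equation}\label{eq:norm}
\Nm_t(\xg)=\prod_{j=1}^d\sigma_{j,t}(\xg)=q,\qquad \xg\in W_t(\Z),
\end{equation}
for integers $t>0$ and $q\neq0$. Here $W\subseteq{\mathbb A}^d$ is defined by polynomials in $\Z[T][X_0,\ldots,X_{d-1}]$, and $W_t$ by their specializations. We call $W$ {\it linear} if these polynomials are linear forms. We write $\|\xg\|=\max|x_i|$.

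Suppose that $\varrho_1$ of the series $\xi_j$ are real and $2\varrho_2$ are not. Amoroso, Masser and Zannier \cite{AMZ2,AMZ3} work under the following hypothesis.
\begin{itemize}
\item[(U)] The ring $\Z[T,\xi]$ has $\varrho_1+\varrho_2-1$ multiplicatively independent units, and the only algebraic numbers in the group generated by the conjugates of a unit are roots of unity.
\end{itemize}

\begin{theorem}[\cite{AMZ3}, Theorem 1.3]\label{thm:AMZ}
Suppose that {\rm(U)} holds, that $d$ is odd, that no field lies strictly between $F$ and $K$, and that $W\ne{\mathbb A}^d$ is linear. Then the solutions of \eqref{eq:norm} with $t\ge t_0$ satisfy $\|\xg\|\le t^C|q|^c$, for effective $c,C,t_0$ depending on $P$ and $W$.
\end{theorem}

The exponent $c$ is left unspecified, except for cubic Thue equations with one real root, where any $c>1$ is allowed \cite[Theorem 1.4]{AMZ3}. We improve Theorem~\ref{thm:AMZ} in five respects.

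(i) We find the optimal exponent of $|q|$ for every linear $W$.

(ii) No functional units are required.

(iii) The parity of $d$ and the intermediate fields are unrestricted. We exclude only those $W$ for which no bound can exist.

(iv) The constant $C$ depends only on $\e$ and on degrees, and $t_0$ is polynomial in the coefficients of $P$ and $W$. The question of such uniformity is raised at the end of the introduction of \cite{AMZ3}.

(v) With some exponent, we obtain a polynomial bound for non-linear $W$ too.

\medskip
Our hypothesis concerns only the expansions at infinity.

\begin{assumption}\label{ass}
Every irreducible factor of $P$ over $\Q((1/T))$ is either linear, or quadratic with non-real roots.
\end{assumption}

This follows from (U) (Lemma~\ref{lem:U}) and is strictly weaker (section~\ref{sec:ex}).

Complex conjugation permutes the $\xi_j$, and so acts on the indices by $j\mapsto\bar\jmath$. A subset of $\{1,\ldots,d\}$, or a vector in $\R^d$, is {\it symmetric} if it is invariant under this action. For an $F$-subspace $U\subseteq K$, let $r_U(I)$ be the rank over $\Omega$ of the forms $\sigma_j$ $(j\in I)$ restricted to $U$. For linear $W$ put
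\begin{equation}\label{eq:kappa}
\kappa=d-\max_{U,I}\frac{|I|\dim U}{r_U(I)}.
\end{equation}
The maximum is over the $F$-subspaces $U\subseteq W$ and the symmetric $I$ with $0<r_U(I)<\dim U$. If there is no such pair, we put $\kappa=d$.

Let $D$ bound the number of equations of $W$, their total degrees, and the total degree of $P$. Let $H\ge3$ bound the absolute values of the coefficients of all these polynomials. Our main result is the following.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold and let $W\neq0$ be linear. There is $C$, effectively computable from $D$, such that the following hold for $0<\e<1$ and all integers $t\ge H^{C/\e^2}$.

{\rm(a)} Every non-zero $\xg\in W_t(\Z)$ satisfies $|\Nm_t(\xg)|\ge t^{-C/\e}\|\xg\|^{\kappa-\e}$. If $\kappa>0$, the solutions of \eqref{eq:norm} satisfy
\begin{equation}\label{eq:main}
\|\xg\|\le t^{C/\e}\,|q|^{1/\kappa+\e}.
\end{equation}

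{\rm(b)} The quotient $|\Nm_t(\xg)|/\|\xg\|^{\kappa}$ is bounded on an infinite subset of $W_t(\Z)$.
\end{theorem}

By (b), the number $1/\kappa$ cannot be lowered for even one large $t$, and if $\kappa=0$ then \eqref{eq:norm} has infinitely many solutions for some $q$. In analogy with Schmidt \cite{Sc1}, call $W$ {\it degenerate} if it contains $\mu K'$, where $\mu\in K^*$ and $K'$ is an intermediate field of $K/F$ having two $F$-embeddings in $\Omega$ that are neither equal nor complex conjugate.

\begin{proposition}\label{prop:kappa}
Let $W$ be linear of dimension $n\ge2$. If $W$ is degenerate then $\kappa=0$, and otherwise $\kappa\ge1/(n-1)$. If $P$ has Galois group $S_d$ or $A_d$ over $F$, and $n\ge3$ or $\varrho_1\ge1$, then $\kappa=d-n$.
\end{proposition}

In particular $1/\kappa\le d-2$ in the situation of Theorem~\ref{thm:AMZ}.

For a fixed $t$, estimates of this strength follow from the Subspace Theorem \cite{Sc1}, with an ineffective constant. We are not able to remove Assumption~\ref{ass} altogether, and to do so would make Roth's Theorem effective for all algebraic numbers: take $P$ independent of $T$. The same goes for the condition that $t$ be large, because $P_0(X)+(T-2)\prod_{j=1}^{d-1}(X-j)$ satisfies the assumption for any monic irreducible $P_0$ of degree $d$. For Thue equations we do weaken the assumption further, in Proposition~\ref{prop:thue}.

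For general $W$ the only obstacle to a polynomial bound is an infinite family of solutions. Here we identify $\Z^d$ with $\Z[\xi_t]$, where $\xi_t=\xi_{1,t}$; this number has degree $d$ by Lemma~\ref{lem:irr}.

\begin{theorem}\label{thm:gen}
Let Assumption~\ref{ass} hold and let $W$ be arbitrary. There is $C$, effectively computable from $D$, with the following property. If $t\ge H^C$ and $\xg$ is a solution of \eqref{eq:norm} with $\|\xg\|>(t|q|)^C$, then there is a unit $v$ of $\Z[\xi_t]$, of infinite order, such that $v^k\xg$ is a solution for every $k\in\Z$.
\end{theorem}

Such a unit cannot exist when $W$ is a translate of a non-degenerate linear space, as we see by applying Theorem~\ref{thm:main} to the points $v^k(v-1)\xg$.

When $q$ is small compared with $t$ we can describe the solutions.

\begin{theorem}\label{thm:spec}
Let Assumption~\ref{ass} hold. There is $C$, effectively computable from $D$, with the following property. Suppose that $t\ge(H|q|)^C$, or that $W$ is linear and $t\ge H^C|q|$. If \eqref{eq:norm} has only finitely many solutions, then each is the value at $t$ of some $\Xg\in W(\Q[T])$ with $\Nm(\Xg)=q$. These $\Xg$ lie in an effectively computable finite set independent of $t$.
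\end{theorem}

For $q=1$, a result of this kind over $\Z[T]$ is \cite[Theorem 2.2]{AMZ2}. It needs no finiteness, but it assumes (U) and that every unit of $\Z[\xi_t]$ is a specialization; \cite[Theorem 2.4]{AMZ2} is a more technical version without the latter condition.

All three theorems rest on an effective parametric Subspace Theorem. Put $F_\infty=\Omega\cap\Q((1/T))$ and $\Gamma=\Gal(\Omega/F_\infty)$. Assumption~\ref{ass} says that the $\Gamma$-orbits on the roots are the sets $\{\xi_j,\xi_{\bar\jmath}\}$. Let $L_1,\ldots,L_N$ be independent linear forms on $\Omega^N$. A {\it base} of a subspace $U$ is a set $B$ of indices such that the $L_i$ $(i\in B)$ restrict to a basis of the dual of $U$. For $\cg\in\R^N$ put
$$
\cg(U)=\min_{B}\sum_{i\in B}c_i ,
$$
the minimum being over the bases of $U$. We do not distinguish between a subspace of $F^N$ and its span over $\Omega$.

\begin{theorem}\label{thm:sub}
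Suppose that $\Gamma$ permutes $L_1,\ldots,L_N$, and let $V$ be a subspace of $F^N$. Suppose that $N\le D$, and that the coefficients of the $L_i$ and of a basis of $V$ are roots of non-zero polynomials in $\Z[T][Y]$ of total degree at most $D$ with coefficients bounded by $H\ge3$. Then there are $C$, effectively computable from $D$, and a set $\mathcal U$ of at most $C$ subspaces of $V$, each with a basis over $\Z[T]$ of degree at most $C$ and coefficients bounded by $H^C$, with the following property.

Let $t\ge H^C$ be an integer, let $Q\ge t$, and put
\begin{equation}\label{eq:eta}
\eta=\Big(\frac{\log H}{\log t}+\frac{\log t}{\log Q}\Big)^{1/2}.
\end{equation}
Let $\cg\in[-D,D]^N$ be constant on $\Gamma$-orbits. Then there is $U\in\mathcal U$ with $\cg(U)\ge-C\eta$ such that $U_t$ contains all solutions of
\begin{equation}\label{eq:box}
|L_{i,t}(\xg)|\le Q^{c_i}\quad(i=1,\ldots,N),\qquad \xg\in V_t(\Z).
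\end{equation}
\end{theorem}

The method is easiest to explain for the form $x-\xi_{1,t}y$ with $\xi_1\in F_\infty$. A Pad\'e approximation $A(T)-\xi_1B(T)$ found by Siegel's Lemma may give no information at $T=t$. Thue's remedy is to differentiate, but this introduces the derivative of $\xi_1$. We therefore specialize the coefficients first. We look for functions $A,B$ on the Galois closure of the curve $P=0$ such that, at each point at infinity, $A-\xi_{j,t}B$ vanishes to high order for the appropriate {\it constant} $\xi_{j,t}$. These conditions survive differentiation. They are also linear in the $\xi_{j,t}$, so their dependence on $t$ costs little in Siegel's Lemma.

The use of Siegel's Lemma and Wronskians on a curve, with numbers depending on the specialization treated as constants, comes from \cite{AMZ1}. It is related to Bombieri's Thue--Siegel principle \cite{Bo}. Here a vector bundle takes the place of the powers of functional units. The shape of Theorem~\ref{thm:sub} and the choice of $U$ follow Faltings--W\"ustholz \cite{FW} and Evertse--Ferretti \cite{EF}, although we use no form of the classical Subspace Theorem.

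Section~\ref{sec:ex} contains examples and section~\ref{sec:aux} some lemmas. Theorems~\ref{thm:sub}, \ref{thm:main} and~\ref{thm:gen} are proved in sections~\ref{sec:sub}, \ref{sec:main} and~\ref{sec:gen}. The examples are checked in section~\ref{sec:ex2}, and Theorem~\ref{thm:spec} is proved in section~\ref{sec:small}. Section~\ref{sec:app} gives consequences for diophantine approximation.

\section{Examples}\label{sec:ex}

By ``$n$ variables'' we mean $W=\langle1,\xi,\ldots,\xi^{n-1}\rangle$, and by ``the exponent'' we mean $1/\kappa$.

We begin with three pencils from \cite{AMZ3}. A Thue equation with a real root and $d\ge3$ has exponent $1/(d-2)$. So for $t\ge t_0(\e)$ the solutions of $x^7+27t^6xy^6-y^7=q$ satisfy
$$
\max\{|x|,|y|\}\le t^{C/\e}|q|^{1/5+\e}.
$$
For $X^5-T^4X-1$ the exponent is $1/2$ in three variables and $1$ in four. For $X(X^4-1)(X^4-T^4)-1$ in eight variables, which is \cite[Proposition 2.1]{AMZ3}, we get $\|\xg\|\le t^{C/\e}|q|^{1+\e}$.

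Assumption~\ref{ass} holds whenever $P$ has total degree $d$ and its part of degree $d$ is a squarefree product of linear forms and definite quadratic forms over $\Q$. The lower terms are arbitrary. An example where (U) fails is
\begin{equation}\label{eq:37}
P=X^3-T^2X-T^2-T .
\end{equation}
An example of even degree, with intermediate fields, is $X^6-(T^6-1)$. In three variables its exponent is $1/2$ rather than $1/3$, so proper subspaces $U$ are needed in \eqref{eq:kappa}.

Finally let $d\ge3$, and let $A_1,\ldots,A_d\in\Z[T]$ be distinct, with $A_2-A_1$ non-constant. Then
\begin{equation}\label{eq:split}
P=(X-A_1)\cdots(X-A_d)\pm1
\end{equation}
is irreducible and satisfies Assumption~\ref{ass}. In \cite[section 2]{AMZ3} the case $d=3$ is treated and the case $d=5$ is left open.

\begin{corollary}\label{cor:thomas}
Suppose also that $A_2-A_1$ is monic. For $q\ne0$ and $t\ge H^C|q|$, every integer solution of
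$$
(x-A_1(t)y)\cdots(x-A_d(t)y)\pm y^d=q
$$
is the value at $t$ of a solution in $\Z[T]^2$ of the same equation with $T$ in place of $t$.
\end{corollary}

Thomas \cite{Th} conjectured that certain such families, with $q=\pm1$, have only the obvious solutions for large $t$. Heuberger \cite{He} proved this under conditions on the degrees, while Ziegler \cite{Zi} found cubic families with further functional solutions. Corollary~\ref{cor:thomas} proves in every degree the part of the conjecture which says that all solutions are functional (see \cite{BB}). The case $d=3$, $q=1$ is in \cite{AMZ2}. We do not classify the functional solutions.

\section{Auxiliary results}\label{sec:aux}

For $f\in\Omega$, let $\deg f$ be the largest exponent of $T$ in $f$, with $\deg0=-\infty$. Heights are absolute and multiplicative.

\begin{convention}
Implied constants depend effectively on $D$ alone. We call $t$ {\rm large} if $t\ge H^A$ for a sufficiently large constant $A$ of this kind. An element of $\Omega$ is {\rm controlled} if it is a root of a non-zero polynomial in $\Z[T][Y]$ of total degree $O(1)$ with coefficients bounded by $H^{O(1)}$. A matrix or polynomial of size $O(1)$ is controlled if its coefficients are. A subspace is controlled if it has a controlled basis.
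\end{convention}

By resultants, sums, products and quotients of controlled elements are controlled, and so are roots of non-zero controlled polynomials. The minimal polynomial of a controlled element obeys bounds of the same shape, by Gelfond's inequality. In particular, linear algebra in dimension $O(1)$ leads from controlled data to controlled data.

\begin{lemma}\label{lem:ctrl}
Let $f\ne0$ be controlled. Then $\deg f=O(1)$, and the following hold.

{\rm(1)} There is $R=H^{O(1)}$ such that every determination of $f$ converges for $|T|\ge R$, and there $H^{-O(1)}\le|f(T)|\,|T|^{-\deg f}\le H^{O(1)}$.

{\rm(2)} For $m\ge1$, the vector formed by $1$ and the coefficients in $f$ of the $T^\nu$ with $\nu\ge-m$ has height at most $H^{O(m)}$.
\end{lemma}
\begin{proof}
The Newton polygon bounds $\deg f$. The series $f_0=fT^{-\deg f}$ is a power series in $T^{-1/e}$ for some $e=O(1)$. Take the minimal polynomial of $f$ in $\Z[T][Y]$. Let $R-1$ exceed the absolute values of the zeros of its discriminant and of its first and last coefficients. Then $f_0^{\pm1}$ are holomorphic in $T^{-1/e}$ for $R\le|T|\le\infty$, and bounded by $H^{O(1)}$ on $|T|=R$. The maximum principle gives (1).

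Part (2) is Schmidt's quantitative Eisenstein Theorem \cite[Theorem 1]{Sc2} applied to $f_0$. It implies that if a power series satisfies a squarefree equation of bounded degree and height $H'$, then $1$ and its first $m$ coefficients form a vector of height at most $(2H')^{O(m)}$.
\end{proof}

So for large $t$, specialization preserves the non-vanishing of controlled elements and the ranks of controlled matrices, and it produces numbers of height $t^{O(1)}$. For a controlled subspace $U$ it gives a subspace $U_t$ of the same dimension.

\begin{lemma}\label{lem:elim}
Consider $O(1)$ controlled polynomial equations and inequations in $O(1)$ unknowns. If they have no solution over $\Omega$, then for large $t$ their specializations have none over $\Qb$. If they have exactly one solution over $\Omega$, then it is controlled.
\end{lemma}
\begin{proof}
Apply elimination of quantifiers to the system with indeterminate coefficients. Solvability over an algebraically closed field of characteristic zero depends only on which of certain fixed integer polynomials vanish at the coefficients. This is unchanged by specialization. For the second claim, eliminate all unknowns but one. The possible values of that unknown form a Boolean combination of zero sets of controlled polynomials. If this set is finite, each of its elements is a root of one of the non-zero polynomials.
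\end{proof}

\begin{lemma}\label{lem:siegel}
Let $S\subseteq\Qb^M$ be a subspace stable under $\Gal(\Qb/\Q)$ and defined by linear equations, each of height at most $A$. Let $\lambda\colon S\to\Qb^k$ be linear and surjective, with $k\ge1$. Then there is $p\in S\cap\Z^M$ with $\lambda(p)\neq0$ and $\|p\|\le(MA)^{M/k}$.
\end{lemma}
\begin{proof}
At most $M$ of the equations suffice. So by Hadamard's inequality the height of $S$, with Euclidean norms at infinity, is at most $(MA)^M$. The space $S$ is defined over $\Q$. By Bombieri--Vaaler \cite[Theorem 2]{BV} it has a basis of integer vectors, the product of whose sup norms is at most its height. At least $k$ of them lie outside $\ker\lambda$, and we take the smallest of these.
\end{proof}

Now let $L_1,\ldots,L_N$ be controlled independent forms. Number them so that $c_1\le\cdots\le c_N$, and put $Z_0=\Omega^N$ and $Z_i=\ker L_1\cap\cdots\cap\ker L_i$. A base of least weight is found by the greedy algorithm, so
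\begin{equation}\label{eq:greedy}
\begin{split}
\cg(U)&=\sum_{i=1}^Nc_i\big(\dim(U\cap Z_{i-1})-\dim(U\cap Z_i)\big)\\
&=c_1\dim U+\sum_{i=1}^{N-1}(c_{i+1}-c_i)\dim(U\cap Z_i).
\end{split}
\end{equation}
The second expression shows that
\begin{equation}\label{eq:super}
\cg(U+U')+\cg(U\cap U')\ge\cg(U)+\cg(U').
\end{equation}

Let $E$ be the Galois closure over $F$ of the field generated by the coefficients of the $L_i$, and let $G=\Gal(E/F)$. Let $\cg^g$ be defined like $\cg$, but with the forms $gL_i$, and put $\bar\cg=|G|^{-1}\sum_{g\in G}\cg^g$. If $U$ is defined over $F$, then $\bar\cg(U)=\cg(U)$. The {\it type} of $U$ is the list, for all $g\in G$, of its bases with respect to the $gL_i$. The type determines $\dim U$ and every $\cg^g(U)$, and it is expressed by the vanishing and non-vanishing of minors.

\begin{lemma}\label{lem:HN}
Let $V\subseteq F^N$ be controlled. Among the $\Omega$-subspaces of $V$ maximizing $\bar\cg$ there is a smallest one, $U(\cg)$. It is controlled and defined over $F$, and it takes $O(1)$ values as $\cg$ varies in $\R^N$.
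\end{lemma}
\begin{proof}
The function $\bar\cg$ takes finitely many values and satisfies \eqref{eq:super}, so its maximizers are closed under intersection. It is invariant under $\Gal(\Omega/F)$, so the smallest maximizer is defined over $F$. A subspace of $V$ of the same type is a maximizer of the same dimension, and hence equals $U(\cg)$. There are $O(1)$ types, and Lemma~\ref{lem:elim} applies in an affine chart of the Grassmannian.
\end{proof}

We can write $E=F(\omega)$ with $\omega$ controlled and integral over $\Z[T]$. Let $\Psi\in\Z[T][Y]$ be its minimal polynomial. For large $t$ the $(g\omega)_t$ are the distinct roots of $\Psi(t,Y)$. A controlled $a\in E$ is a polynomial in $\omega$ with controlled coefficients in $F$. Hence for each $\sigma\in\Gal(\Qb/\Q)$ there is $\tau\in G$ with
\begin{equation}\label{eq:tau}
\sigma(a_t)=(\tau a)_t\qquad\hbox{for controlled }a\in E.
\end{equation}

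Lastly, $\eta\log Q\le(\log H/\log t)^{1/2}\log Q+(\log t\log Q)^{1/2}$. Therefore, for any $A\ge1$,
\begin{equation}\label{eq:eps}
Q^{A\eta}\le t^{A^2/\e}Q^{\e}\qquad\hbox{if } t\ge H^{4A^2/\e^2}.
\end{equation}

\section{Proof of Theorem~\ref{thm:sub}}\label{sec:sub}

The essential case is that in which there is no exceptional subspace.

\begin{proposition}\label{prop:key}
Let $L_1,\ldots,L_N$ be controlled independent forms with coefficients in $F_\infty$. Let $c_i=O(1)$, and suppose that $\cg(U)\le0$ for all subspaces $U$ of $F^N$. Then for large $t$, all $Q\ge t$ and all non-zero $\xg\in\Z^N$,
$$
\max_i|L_{i,t}(\xg)|\,Q^{-c_i}\ge Q^{-O(\eta)}.
$$
\end{proposition}

\begin{proof}
Put $m=\log Q/\log t\ge1$ and $k=\lceil\eta m\rceil$. Since $\eta m\ge1$ and $\eta\le\sqrt2$, we have
\begin{equation}\label{eq:sizes}
k\ll m,\qquad t^k\le Q^{2\eta},\qquad H^mt=Q^{\eta^2}\le Q^{2\eta}.
\end{equation}
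We keep $E,G,\omega,\Psi$ from section~\ref{sec:aux}. Let $\Delta\in\Z[T]$ be the discriminant of $\Psi$, and $\ell$ its degree. Let $\eg_1,\ldots,\eg_N$ be the basis dual to the $L_i$.

Let $\mathcal C$ be the smooth projective curve over $\Qb$ with function field $\F=\Qb E\subset\Omega$. Let $\Oc$ be the integral closure of $\Qb[T]$ in $\F$, and let $G_0=\Gal(\F/\Qb(T))\subseteq G$. The image $G_\infty$ of $\Gamma$ in $G$ fixes the $L_i$ and the $\eg_i$. The group $\Gamma$ contains the monodromy $T^\nu\mapsto\exp(2\pi\sqrt{-1}\,\nu)T^\nu$. It also contains $\Gal(\Qb/\Q)$, acting on the coefficients of series, and therefore $G=G_0G_\infty$. So $\bar\cg$ is also the average of the $\cg^g$ over $G_0$.

For $h\in G_0$ consider the dual bases with constant coefficients
$$
L_i^h=(h^{-1}L_i)_t,\qquad \eg_i^h=(h^{-1}\eg_i)_t .
$$
For $U\subseteq\Qb^N$, let $\cg_h(U)$ be the least weight of a base with respect to the $L_i^h$. By Lemma~\ref{lem:HN} and our hypothesis, $\bar\cg\le0$ on all subspaces of $\Omega^N$. By Lemma~\ref{lem:elim}, every type that occurs over $\Qb$ for the specialized forms also occurs over $\Omega$. Hence
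\begin{equation}\label{eq:ss}
\sum_{h\in G_0}\cg_h(U)\le0\qquad\hbox{for all }U\subseteq\Qb^N.
\end{equation}

\smallskip
{\it Step 1: a zero estimate.} We claim that the only $\yg\in\Oc^N$ with
\begin{equation}\label{eq:zero}
\deg L_i^h(h\yg)<mc_i-N\ell\qquad(h\in G_0,\ 1\le i\le N)
\end{equation}
is $\yg=0$. This is a Wronskian argument of the kind used in \cite{BM}.

Suppose $\yg\ne0$. Write $\yg=f_1{\bf u}_1+\cdots+f_r{\bf u}_r$, where the $f_j\in\Oc$ are independent over $\Qb$ and the ${\bf u}_j$ form a basis of some $U\subseteq\Qb^N$. The Wronskian $w$ of the $f_j$ with respect to $T$ is non-zero. As $\Delta$ vanishes at every finite branch point, $\Delta\,d/dT$ preserves $\Oc$. By induction so does $\Delta^j(d/dT)^j$. Thus $\Delta^{r(r-1)/2}w\in\Oc$, and its norm is a non-zero polynomial. This gives
$$
\sum_{h\in G_0}\deg hw\ge-|G_0|\,\ell\, r(r-1)/2 .
$$
On the other hand, let $B$ be a base of $U$ of least weight for the $L_i^h$. Then $hw$ is a non-zero constant times the Wronskian of the $L_i^h(h\yg)$, $i\in B$. Differentiation does not raise degrees, so $\deg hw<m\cg_h(U)-rN\ell$. Summing over $h$ and using \eqref{eq:ss}, we reach a contradiction.

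\smallskip
{\it Step 2: interpolation.} Put $b_i=\lceil-mc_i\rceil+k+(N+1)\ell$. Consider linear forms $s$ in $N$ variables, with coefficients in $\Oc$, such that
\begin{equation}\label{eq:sec}
\deg\,(hs)(\eg_i^h)\le b_i\qquad(h\in G_0,\ 1\le i\le N).
\end{equation}
We claim that the Taylor expansion of $s$ at $t$ can be prescribed arbitrarily modulo $(T-t)^k$.

The points of $\mathcal C$ at infinity correspond to the valuations $f\mapsto-\deg hf$. Two elements $h,h'$ give the same point only if $h'h^{-1}$ is a power of the monodromy, and then $L_i^h=L_i^{h'}$. So our forms $s$ are the global sections of a vector bundle $\mathcal E$ of rank $N$. It is trivial on the affine part of $\mathcal C$, and its stalk at the point given by $h$ is freely generated by the $T^{b_i}L_i^h$. Evaluation at $t$ defines a point $\mathfrak p$ of $\mathcal C$ with local parameter $T-t$. It suffices to prove that $H^1(\mathcal C,\mathcal E(-k\mathfrak p))=0$.

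By Serre duality, this space is dual to the space of sections $\yg_0\,dT$ of $\mathcal E^\vee\otimes\mathcal K(k\mathfrak p)$, where $\mathcal K$ is the canonical bundle. Since $dT$ has poles at infinity, such a section satisfies $\deg L_i^h(h\yg_0)<-b_i$. At finite points the order of $dT$ is at most that of $\Delta$. So $\yg=\Delta\cdot(T-t)^k\yg_0$ lies in $\Oc^N$ and satisfies \eqref{eq:zero}. By Step 1 it vanishes, and the claim follows.

\smallskip
{\it Step 3: an auxiliary form over $\Z$.} Consider linear forms $p$ in $N$ variables with coefficients in $\Qb[T,Y,Z]$, of degree less than $|G|$ in each of $Y,Z$ and at most $M_0$ in $T$. Here $M_0=O(m)$ will be fixed below. These $p$ have $M=O(m)$ numerical coefficients. For $g,h\in G$ put $p_{g,h}=p(T,h\omega,(g\omega)_t)$. Let $S\subseteq\Qb^M$ be the space of $p$ with
\begin{equation}\label{eq:S}
\deg p_{g,h}\big((gh^{-1}\eg_i)_t\big)\le b_i+\ell\qquad(g,h\in G,\ 1\le i\le N).
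\end{equation}
These conditions say that certain coefficients of Puiseux series vanish. Each such linear equation involves the coefficients of the $T^\nu$, $\nu\ge-O(m)$, in $O(1)$ controlled series, multiplied by $O(1)$ numbers of height $t^{O(1)}$. By Lemma~\ref{lem:ctrl}(2), its height is at most $H^{O(m)}t^{O(1)}=Q^{O(\eta^2)}$.

The space $S$ is Galois stable. To see this, take $\sigma\in\Gal(\Qb/\Q)$, with $\tau$ as in \eqref{eq:tau}. Acting on the coefficients of series, $\sigma$ induces some $\gamma\in G_\infty$. It preserves degrees, and it takes the series in \eqref{eq:S} to
$$
(\sigma p)_{\tau g,\gamma h}\big((\tau gh^{-1}\eg_i)_t\big).
$$
Since $\gamma$ fixes $\eg_i$, we have $\tau gh^{-1}\eg_i=(\tau g)(\gamma h)^{-1}\eg_i$. So $\sigma p\in S$ whenever $p\in S$.

Put $\Phi_p=\sum_{g\in G}p_{g,g}$. Let $\lambda(p)\in\Qb^k$ consist of the first $k$ Taylor coefficients at $t$ of the function $\Phi_p(\xg)$. We show that $\lambda$ is surjective on $S$. Let $\theta(Z)$ be the polynomial of degree less than $|G|$ which is $1$ at $\omega_t$ and $0$ at the other $(g\omega)_t$. Given $s$ as in \eqref{eq:sec}, put
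$$
p=\theta(Z)\sum_{h\in G_0}\frac{\Delta}{\Psi_Y(T,h\omega)}\cdot\frac{\Psi(T,Y)}{Y-h\omega}\cdot hs .
$$
The coefficients of the sum lie in $\Oc$ and are $G_0$-invariant, so they lie in $\Qb[T]$. By \eqref{eq:sec} their degrees are at most $\max b_i+O(1)=O(m)$, and this fixes $M_0$. We have $p_{g,h}=\Delta\, hs$ if $g=1$ and $h\in G_0$, and $p_{g,h}=0$ otherwise. So $p\in S$ and $\Phi_p=\Delta s$. As $\Delta(t)\ne0$ and $\xg\ne0$, surjectivity follows from Step 2.

Since $M/k\ll1/\eta$, Lemma~\ref{lem:siegel} now provides $p\in S$, with integer coefficients, such that
$$
\lambda(p)\neq0,\qquad\|p\|\le Q^{O(\eta)}.
$$

\smallskip
{\it Step 4: conclusion.} Write $\partial_j=(d/dT)^j/j!$, and choose $j<k$ such that $\rho=(\partial_j\Phi_p(\xg))_t\ne0$.

We first bound $\rho$ from below. Expanding $\Psi(T+z,\sum_lz^l\partial_l\omega)=0$ in powers of $z$, we find by induction that $\Psi_Y(T,\omega)^{2l-1}\partial_l\omega\in\Z[T,\omega]$ for $l\ge1$. Now $\Psi_Y(T,\omega)$ divides $\Delta$ in this ring. So by the Leibniz rule, $\Delta^{2j}\partial_j$ preserves $\Z[T,\omega]$. It also commutes with $G$. Hence
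$$
\Delta(t)^{2j}\rho=\sum_{g\in G}\psi\big(t,(g\omega)_t,(g\omega)_t\big)
$$
for some $\psi\in\Z[T,Y,Z]$. The right side is symmetric in the roots of $\Psi(t,Y)$, so it is a rational integer. Thus $|\rho|\ge t^{-O(k)}\ge Q^{-O(\eta)}$.

For the upper bound put $\phi_i=\Phi_p(\eg_{i,t})$, so that
$$
\Phi_p(\xg)=\sum_{i=1}^NL_{i,t}(\xg)\,\phi_i .
$$
The conditions \eqref{eq:S} with $g=h$ give $\deg\phi_i\le b_i+\ell=-mc_i+O(k)$. Take $R$ from Lemma~\ref{lem:ctrl} for the conjugates of $\omega$. On $|T|=R$, all determinations of $\phi_i$ are bounded by $\|p\|H^{O(m)}t^{O(1)}\le Q^{O(\eta)}$. Apply the maximum principle to $T^{-b_i-\ell}\phi_i$ on $R\le|T|\le\infty$. By \eqref{eq:sizes}, for $|T-t|\le1$ we get
$$
|\phi_i(T)|\le Q^{O(\eta)}(2R)^{O(m)}t^{-mc_i+O(k)}\le Q^{-c_i+O(\eta)} .
$$
By Cauchy's inequality $(\partial_j\phi_i)_t$ obeys the same bound. The $L_{i,t}(\xg)$ are constants, so
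$$
|\rho|\le Q^{O(\eta)}\max_i|L_{i,t}(\xg)|\,Q^{-c_i}.
$$
Together with the lower bound, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
The span of the $\Gamma$-orbit of $L_i$ is also spanned by the controlled forms $\sum_{\gamma\in G_\infty}\gamma(\omega^jL_i)$, $0\le j<|G|$, whose coefficients lie in $F_\infty$. Replace each orbit by a basis chosen among these forms. By \eqref{eq:greedy} this does not change $\cg(U)$, and it costs a factor $t^{O(1)}$ in \eqref{eq:box}. So, allowing this factor, we may suppose that the $L_i$ are defined over $F_\infty$. Let $\mathcal U$ be the set of subspaces given by Lemma~\ref{lem:HN}.

Take $U=U(\cg')$ with $c_i'=c_i+C\eta/N$. Comparison with the zero subspace gives $\cg(U)\ge-C\eta$. Suppose that a solution $\xg$ lies outside $U_t$. Then $U\ne V$, and we put
$$
\mu=\max_{U'}\frac{\cg(U')-\cg(U)}{\dim U'-\dim U},
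$$
over the $F$-subspaces with $U\subsetneq U'\subseteq V$. Clearly $\mu=O(1)$. The choice of $U$ gives $\mu\le-C\eta/N$.

Choose a controlled matrix $\pi$ over $\Z[T]$ inducing an isomorphism $V/U\to F^{N'}$. In the notation of \eqref{eq:greedy}, put $Z_i'=\pi(V\cap Z_i)$. There are $N'$ indices $i$ with $Z'_i\ne Z'_{i-1}$. For each of them choose a controlled form $L_i'$ over $F_\infty$ that vanishes on $Z_i'$ but not on $Z'_{i-1}$, and give it the weight $c_i$. These forms are independent. On $V$, the form $L_i'\circ\pi$ is a controlled combination of $L_1,\ldots,L_i$. Hence the non-zero integer vector $\xg'=\pi_t\xg$ satisfies $|L'_{i,t}(\xg')|\le t^{O(1)}Q^{c_i}$.

For $U\subseteq U'\subseteq V$, the space $\pi(U')\cap Z_i'=\pi(U'\cap Z_i)$ has dimension $\dim(U'\cap Z_i)-\dim(U\cap Z_i)$. So by \eqref{eq:greedy} the weight of $\pi(U')$ is $\cg(U')-\cg(U)$. Proposition~\ref{prop:key} therefore applies to the $L_i'$ with the weights $c_i-\mu$. It gives $t^{O(1)}Q^\mu\ge Q^{-O(\eta)}$, that is, $-\mu\ll\eta$. The implied constant is independent of $C$, so this is a contradiction if $C$ is large enough.
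\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

From here on, $G$ is the Galois group of $P$ over $F$, acting on $\{1,\ldots,d\}$. It permutes the bases of any $F$-subspace of $K$ with respect to the $\sigma_j$.

\begin{proof}[Proof of Proposition~\ref{prop:kappa}]
Let $(U,I)$ be as in \eqref{eq:kappa}, with $u=\dim U$ and $r=r_U(I)$. Every base $B$ of $U$ has $|B\cap I|\le r$. By transitivity, the average of $|gB\cap I|$ over $G$ is $u|I|/d$. So $u|I|\le dr$, and $\kappa\ge0$. Since $r\le n-1$, a positive $\kappa$ is at least $1/(n-1)$.

Suppose $u|I|=dr$. Then $|B\cap I|=r$ for every base, so the complement of $I$ has rank $u-r$. Identify $K\otimes_F\Omega$ with $\Omega^d$ through the $\sigma_j$. Then $U\otimes\Omega$ is the direct sum of its projections to the coordinates inside and outside $I$, so it is stable under the idempotent ${\bf 1}_I$. Now $K'=\{a\in K: aU\subseteq U\}$ is a field. Being defined by linear conditions, it satisfies ${\bf 1}_I\in K'\otimes\Omega$. Take $i\in I$ and $j\notin I$. Then $\sigma_j$ differs on $K'$ from both $\sigma_i$ and $\sigma_{\bar\imath}$. As $U\supseteq\mu K'$ for any $\mu\in U$, the space $W$ is degenerate.

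Conversely, if $W$ is degenerate take $U=\mu K'$. Let $I$ consist of the $j$ such that $\sigma_j$ agrees on $K'$ with $\sigma_1$ or with its complex conjugate. Then $r<u$ and $|I|=rd/u$, so $\kappa=0$.

If $G$ is $S_d$ or $A_d$, then every set of $u$ indices is a base of $U$. So $r=|I|$ whenever $r<u$, and the quotient in \eqref{eq:kappa} is $u$. The value $n$ is attained with $U=W$ and a suitable $I=\{j,\bar\jmath\}$.
\end{proof}

The next lemma is an instance of Runge's method.

\begin{lemma}\label{lem:irr}
Under Assumption~\ref{ass}, $P(t,X)$ is irreducible over $\Q$ for large $t$.
\end{lemma}
\begin{proof}
A proper monic factor in $\Z[X]$ equals $\prod_{j\in I}(X-\xi_{j,t})$ with $I$ symmetric. The coefficients of $\prod_{j\in I}(X-\xi_j)$ then lie in $F_\infty$, and one of them, say $f$, is not in $\Q[T]$. Write $f=f^++f^-$, with $f^+\in\Q[T]$ and $f^-\neq0$ of degree at most $-1$. By Lemma~\ref{lem:ctrl}, $f^+_t$ has denominator at most $H^{O(1)}$, and $0<|f_t^-|\le H^{O(1)}/t$. So $f_t\notin\Z$, a contradiction.
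\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Put $\alpha_j=\sigma_{j,t}(\xg)$ and $Q=\max|\alpha_j|$, so that $t^{-O(1)}\le Q/\|\xg\|\le t^{O(1)}$. By Lemma~\ref{lem:irr}, $q=\prod\alpha_j$ is a non-zero integer. We may therefore suppose that $Q\ge t$. Write $|\alpha_j|=Q^{c_j}$. Then $1-d\le c_j\le1$. The vector $\cg$ is symmetric, and so it is constant on $\Gamma$-orbits by Assumption~\ref{ass}. Theorem~\ref{thm:sub} gives a controlled $U\subseteq W$ with $\xg\in U_t$ and $\cg(U)\ge-O(\eta)$.

Put $u=\dim U$ and $I_z=\{j:c_j<1-z\}$ for $z\ge0$. By \eqref{eq:greedy},
$$
\int_0^\infty r_U(I_z)\,dz=u-\cg(U)\le u+O(\eta).
$$
If $r_U(I_z)=u$, then on $U$ each $\sigma_j$ is a controlled combination of those with index in $I_z$. This gives $Q\le t^{O(1)}Q^{1-z}$, so $z\ll\eta$. For all other $z$, \eqref{eq:kappa} gives $|I_z|\le(d-\kappa)r_U(I_z)/u$. Hence
$$
d-\frac{\log|q|}{\log Q}=\sum_j(1-c_j)=\int_0^\infty|I_z|\,dz\le d-\kappa+O(\eta).
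$$
So $|q|\ge Q^{\kappa-O(\eta)}$, and \eqref{eq:eps} yields the first claim. If $\kappa>0$ then $\kappa\ge1/d$, and \eqref{eq:main} follows on replacing $\e$ by $\e/(2d^2)$ and increasing $C$.

(b) This is trivial if $\kappa=d$. Otherwise let $(U,I)$ attain the maximum in \eqref{eq:kappa}, with $u=\dim U$ and $r=r_U(I)$. To obtain a uniform range of $t$, we first replace $U$ by a controlled subspace. Put $c_j=1-u/r$ for $j\in I$ and $c_j=1$ otherwise, so that $\cg(U')=\dim U'-r_{U'}(I)u/r$ for every $F$-subspace $U'$. In particular $\cg(U)=0$. Add $1/(2d^2)$ to each $c_j$ and apply Lemma~\ref{lem:HN}. We obtain a controlled non-zero $U'\subseteq W$ with $\cg(U')\ge-1/(2d)$. As $r\cg(U')\in\Z$, in fact $\cg(U')\ge0$.

For $A,X>0$, consider the real points of $U'_t$ with
$$
\|\xg\|\le X,\qquad|\sigma_{j,t}(\xg)|\le AX^{1-u/r}\quad(j\in I).
$$
Since $I$ is symmetric, the real and imaginary parts of these forms have rank $r'=r_{U'}(I)\ge1$. For large $X$ the volume of this convex body is at least a positive constant, depending on $t$, times $A^{r'}X^{\cg(U')}$. Fix $A$ large. By Minkowski's Theorem the body contains a non-zero integer point for all large $X$. As $1-u/r<0$ and $\sigma_{j,t}(\xg)\neq0$, infinitely many points arise as $X\to\infty$. They satisfy $|\sigma_{j,t}(\xg)|\le A\|\xg\|^{1-u/r}$ for $j\in I$. So their norms are at most a constant times $\|\xg\|^{d-|I|u/r}=\|\xg\|^\kappa$.
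\end{proof}

\section{Proof of Theorem~\ref{thm:gen}}\label{sec:gen}

Define $\alpha_j$ and $Q$ as before, and write $|\alpha_j|=Q^{w_j}$. The vector ${\bf w}$ is symmetric, $w_j=O(1)$ and $\max w_j=1$. For large $C$ we have $Q\ge(t|q|)^{C/2}$, so
\begin{equation}\label{eq:small}
\eta\ll C^{-1/2},\qquad 0\le w_1+\cdots+w_d\le2/C .
\end{equation}
The implied constants below do not depend on $C$.

Let ${\bf m}(\Xg)$ be the vector of all monomials of degree at most $D$ in $X_0,\ldots,X_{d-1}$. The equations of $W$ say that ${\bf m}(\Xg)$ lies in a certain controlled linear space $V$. For ${\bf a}\in\Z_{\ge0}^d$ with $\sum a_j\le D$, define the linear form $L_{\bf a}$ by
$$
L_{\bf a}({\bf m}(\Xg))=\prod_j\sigma_j(\Xg)^{a_j}.
$$
These forms are a basis of the space of linear forms, and $G$ permutes them. The weights $c_{\bf a}={\bf a}\cdot{\bf w}$ are constant on $\Gamma$-orbits. Theorem~\ref{thm:sub} gives a controlled $U\subseteq V$, defined over $F$, with ${\bf m}(\xg)\in U_t$ and
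$$
\bg_B\cdot{\bf w}\ge-O(\eta),\qquad\hbox{where }\bg_B=\sum_{{\bf a}\in B}{\bf a},
$$
for every base $B$ of $U$. The group $G$ permutes the $\bg_B$, and $\sum_gg\bg_B$ is a multiple of $(1,\ldots,1)$. With \eqref{eq:small}, this gives $|\bg_B\cdot{\bf w}|\ll C^{-1/2}$ for all $B$.

Let $\Lambda\subseteq\R^d$ be the space orthogonal to all the $\bg_B$. We claim that $\Lambda$ contains a non-zero symmetric vector with coordinate sum zero. These requirements form a homogeneous linear system with integer coefficients $O(1)$, which ${\bf w}$ satisfies up to $O(C^{-1/2})$. If it had only the zero solution, we would get $\|{\bf w}\|\ll C^{-1/2}$. For large $C$ this contradicts $\max w_j=1$.

Let $(n_{ij})$ be an integer matrix which is a non-zero multiple of the orthogonal projection on $\Lambda$. It commutes with $G$. By \eqref{eq:tau} it therefore commutes with the Galois group of $P(t,X)$. So if $u_1,\ldots,u_d$ are the conjugates of a unit of $\Q(\xi_t)$, then $v_i=\prod_ju_j^{n_{ij}}$ are the conjugates of a unit $v$ of the same field. By Dirichlet's Theorem, the vectors $(\log|u_j|)_j$ span the symmetric vectors of sum zero. By the claim, we can thus choose $v$ of infinite order. After passing to a power, $v$ is a unit of $\Z[\xi_t]$ of norm $1$. By construction, ${\bf v}=(v_1,\ldots,v_d)$ satisfies ${\bf v}^{\bg_B}=1$ for all $B$.

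Consider the linear map which multiplies each coordinate $L_{{\bf a},t}$ by ${\bf v}^{\bf a}$. The non-zero Pl\"ucker coordinates of $U_t$ are indexed by the bases $B$, and they are multiplied by ${\bf v}^{\bg_B}=1$. So the map preserves $U_t$. Its $k$-th power takes ${\bf m}(\xg)$ to ${\bf m}(v^k\xg)$, which therefore lies in $V_t$. Hence $v^k\xg\in W_t(\Z)$, and its norm is $q$.\qed

\section{Justification of the examples}\label{sec:ex2}

\begin{lemma}\label{lem:U}
Hypothesis {\rm(U)} implies Assumption~\ref{ass}.
\end{lemma}
\begin{proof}
Let $s$ be the number of irreducible factors of $P$ over $\Q((1/T))$. The roots of each factor form a symmetric set. So $s\le\varrho_1+\varrho_2$, with equality exactly when Assumption~\ref{ass} holds. For a unit $u$ of $\Z[T,\xi]$, the vector $(\deg\sigma_ju)_j$ has sum zero and is constant on the roots of each factor. If it vanishes, the characteristic polynomial of $u$ has constant coefficients, so $u$ is a root of unity by (U). Hence $\varrho_1+\varrho_2-1\le s-1$.
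\end{proof}

The criterion on the part of degree $d$ is Hensel's Lemma for $T^{-d}P(T,TX)$ over $\Q[[1/T]]$.

In two variables the only possible $U$ in \eqref{eq:kappa} is $W$, and $r_W(I)=1$ means $|I|=1$. So $\kappa=d-2$ if there is a real root. The three pencils taken from \cite{AMZ3} satisfy (U), and the nonic has group $S_9$, by \cite[section 7]{AMZ3}. The quintic has group $S_5$ because $X^5-X-1$ does. So Proposition~\ref{prop:kappa} gives their exponents.

The projective closure of \eqref{eq:37} is $X^3-T^2X=T^2S+TS^2$. This is the elliptic curve $y^2+y=x^3-x$ of conductor $37$, which has no non-trivial rational torsion. The three points with $S=0$ are rational. Two independent units would make their differences torsion, so (U) fails.

For $X^6-(T^6-1)$ in three variables, $U=W$ contributes $3$ to the maximum in \eqref{eq:kappa}, by the Vandermonde determinant. If $\dim U=2$ and $r_U(I)=1$, then the $\xi_j$ $(j\in I)$ are roots of a non-zero polynomial of degree at most $2$, so $|I|\le2$. Equality holds for $U=\langle1,\xi^2\rangle$ and the two real roots. Thus $\kappa=6-4=2$.

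Now consider \eqref{eq:split}. For each $i$ the product $\Pi_i=\prod_{j\ne i}(A_i-A_j)$ is non-constant. With $X=A_i+Z$, the equation $P=0$ becomes
$$
Z=\mp\,\Pi_i^{-1}\prod_{j\neq i}\Big(1+\frac Z{A_i-A_j}\Big)^{-1}.
$$
The right side is a contraction of $T^{-1}\Q[[1/T]]$. So $P$ has $d$ distinct roots in $\Q((1/T))$. If $P_1$ is a monic factor of $P$ in $\Z[T][X]$, then each $P_1(A_i)$ is $\pm1$. As $A_i-A_j$ divides $P_1(A_i)-P_1(A_j)$, two of these values agree whenever $A_i-A_j$ is non-constant. Every $A_i$ differs from $A_1$ or from $A_2$ by a non-constant polynomial, so all $d$ values agree. Therefore $P_1$ has degree $0$ or $d$.

\section{Small solutions}\label{sec:small}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Let $\xg$ be a solution and $\alpha_j=\sigma_{j,t}(\xg)$. By Theorem~\ref{thm:gen} and $|q|\le t$, we have $t^{-O(1)}\le|\alpha_j|\le t^{O(1)}$.

For real $\xi_j$ put $M_j=\sigma_j$ and $t^{c_j}=|\alpha_j|$. For a pair $j<\bar\jmath$ put
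$$
M_j=\sigma_j+\sigma_{\bar\jmath},\quad M_{\bar\jmath}=\frac{\sigma_j-\sigma_{\bar\jmath}}{\xi_j-\xi_{\bar\jmath}},\qquad t^{c_j}=|\alpha_j|,\quad t^{c_{\bar\jmath}}=\frac{|\alpha_j|}{|\xi_{j,t}-\xi_{\bar\jmath,t}|}.
$$
By Assumption~\ref{ass} the $M_j$ have coefficients in $F_\infty$. We have $c_j=O(1)$. The norms $\max_j|M_{j,t}(\yg)|t^{-c_j}$ and $\max_j|\sigma_{j,t}(\yg)/\alpha_j|$ agree up to a factor $2$.

We now construct a reduced basis of $\Q[T]^d$, as in Mahler \cite{Ma}. For $\bg\ne0$ put $\nu(\bg)=\max_j(\deg M_j(\bg)-c_j)$. The {\it leading vector} of $\bg$ is the vector in $\Q^d$ whose $j$-th entry is the coefficient of $T^{c_j+\nu(\bg)}$ in $M_j(\bg)$. Start from the standard basis $\bg_1,\ldots,\bg_d$, and write $\nu_i=\nu(\bg_i)$. Leading vectors whose $\nu_i$ are incongruent modulo $\Z$ have disjoint supports. So if the leading vectors are dependent, there is a relation among some with congruent $\nu_i$. Choose $\bg_i$ in this relation with $\nu_i$ largest. Adding to it suitable rational multiples of the $T^{\nu_i-\nu_l}\bg_l$, for the other $\bg_l$ in the relation, lowers $\nu_i$.

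Throughout the process $\sum\nu_i\ge\deg\det(M_1,\ldots,M_d)-\sum c_j$. So each $\nu_i$ stays in a bounded part of $\bigcup_j(\Z-c_j)$, and the process stops after $O(1)$ steps. By Lemma~\ref{lem:ctrl}(2) the final basis is controlled. It has determinant $1$. Its leading vectors are independent, so
$$
\deg\det(M_j(\bg_i))=\sum c_j+\sum\nu_i .
$$

Write $\xg=\sum z_i\bg_{i,t}$ and put $\Xg=\sum z_i\bg_i$. The $z_i$ are rational, with denominators at most $H^{O(1)}$. Cramer's rule and Lemma~\ref{lem:ctrl}(1) give $|z_i|\le H^{O(1)}t^{-\nu_i}$. By the comparison of norms,
\begin{equation}\label{eq:z}
|z_i|\,t^{\deg\sigma_j(\bg_i)}\le H^{O(1)}|\alpha_j|\qquad\hbox{for all }i,j.
\end{equation}
A non-zero $z_i$ has $|z_i|\ge H^{-O(1)}$, so $t^{\deg\sigma_j(\Xg)}\le H^{O(1)}|\alpha_j|$. Multiplying over $j$ gives $t^{\deg\Nm(\Xg)}\le H^{O(1)}|q|<t$. So the polynomial $\Nm(\Xg)$ is constant, and it equals $q$.

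Multiplying \eqref{eq:z} over $j$ gives $|z_i|^d\le H^{O(1)}|q|$. Thus $\Xg$ has degree $O(1)$, denominator at most $H^{O(1)}$, and coefficients at most $H^{O(1)}|q|^{1/d}$. This confines it to a finite set.

Finally, substitute $\Xg$ in an equation of $W$ and clear denominators. We get a polynomial in $\Z[T]$ which vanishes at $t$. Its coefficients are at most $(H|q|)^{O(1)}$, and at most $H^{O(1)}|q|$ if $W$ is linear. They are therefore less than $t$ in absolute value, so the polynomial is zero.
\end{proof}

The range $t\ge H^C|q|$ is optimal in $q$. For $P=X^3+TX-1$, the units of $\Q[T,\xi]=\Q[\xi,\xi^{-1}]$ all have cubes as norms. Yet $x^3+txy^2-y^3=t$ has the solution $(1,1)$ for every $t$.

\begin{proof}[Proof of Corollary~\ref{cor:thomas}]
Here $\kappa=d-2>0$, so Theorems~\ref{thm:main} and~\ref{thm:spec} give a solution in $\Q[T]^2$. Suppose that a prime $p$ divides its least common denominator. Clearing this denominator and reducing modulo $p$, we find a root $Z$ of $P$ in $\F_p(T)$, and hence in $\F_p[T]$. Then $\prod(Z-A_i)=\mp1$, so $A_2-A_1$ is constant modulo $p$. This is a contradiction.
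\end{proof}

\section{Approximation measures}\label{sec:app}

\begin{corollary}\label{cor:lin}
Let $f_1,\ldots,f_n\in F_\infty$ be linearly independent over $F$, with $n\le D$. Suppose that they are roots of polynomials bounded by $D$ and $H$ as in Theorem~\ref{thm:sub}. There is $C$, effectively computable from $D$, such that for $0<\e<1$, all integers $t\ge H^{C/\e^2}$ and all non-zero $\xg\in\Z^n$,
$$
|x_1f_{1,t}+\cdots+x_nf_{n,t}|\ge t^{-C/\e}\|\xg\|^{1-n-\e}.
$$
\end{corollary}
\begin{proof}
We may suppose $\e\le1/2$. Take $L_1=\sum f_iX_i$, $L_i=X_i$ for $i\ge2$, and $\cg=(1-n,1,\ldots,1)$. The form $L_1$ vanishes on no non-zero subspace of $F^n$, so $\cg(U)\le0$ for all $U$. Proposition~\ref{prop:key} and \eqref{eq:eps} give
$$
\max\{|L_{1,t}(\xg)|Q^{n-1},\ \|\xg\|/Q\}\ge t^{-A/\e}Q^{-\e}
$$
for all $Q\ge t$, with $1\le A\ll1$. Choose $Q^{1-\e}=2t^{A/\e}\|\xg\|$. The second term is then less than the right side, so $|L_{1,t}(\xg)|\ge t^{-A/\e}Q^{1-n-\e}$. It remains to rescale $\e$.
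\end{proof}

For $1,\xi,\xi^2,\xi^3$, with $\xi$ the real root of $X^5+4T^4X-1$, we get the effective exponent $3+\e$. In \cite[section 9]{AMZ3} the exponent is some number less than $4$.

Corollary~\ref{cor:lin} has several predecessors. Binomial and cubic irrationals are treated by hypergeometric and related methods, for instance in \cite{Ba,AZ}. Chudnovsky \cite{Ch} announced measures of Roth quality for values of algebraic functions, and we claim no priority for the statement with $n=2$. For $G$-functions see \cite{CC}, where the functions satisfy a differential system, and \cite{Zu}. For $E$-functions and the zero estimates needed in the graded Pad\'e method, see \cite{FR}.

We end with a result that does not need Assumption~\ref{ass}. The filtration by powers of a polynomial in its proof is borrowed from Corvaja and Zannier \cite{CZ}.

\begin{proposition}\label{prop:thue}
Suppose that every real root of $P$ has degree at most $e$ over $\Q((1/T))$, where $1\le e<d/2$. For $\e>0$ there is $C$, effectively computable from $D$ and $\e$, such that for $t\ge H^C$ and $q\ne0$ the integer solutions of $\prod_j(x-\xi_{j,t}y)=q$ satisfy
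$$
\max\{|x|,|y|\}\le t^C|q|^{1/(d-2e)+\e}.
$$
\end{proposition}
\begin{proof}
Implied constants may now depend on $\e$. We may suppose that $x,y$ are coprime and that $Q=\max\{|x|,|y|\}\ge t^C$. Any two of the factors $x-\xi_{j,t}y$ determine $x$ and $y$. So all of them are at least $t^{-O(1)}Q$ in absolute value, with at most one exception, which must come from a real root. If there is no exception we are done. Otherwise let $R(X,Y)$ be the homogenized minimal polynomial of that root over $F_\infty$, of degree $e'\le e$. It suffices to prove $|R_t(x,y)|>Q^{-e'-\e}$. For then $|q|\ge t^{-O(1)}Q^{d-2e-\e}$, and we can rescale $\e$.

Suppose not. For an integer $M$ put $n=e'M-1$. The products $R^iX^aY^{n-e'i-a}$, with $0\le i<M$ and $0\le a<e'$, are a basis of the binary forms of degree $n$. View them as linear forms in the monomials. At $(x,y)$ they satisfy \eqref{eq:box} with the weights $n-i(2e'+\e)$. The average weight is $e'-1-\e(M-1)/2$, and we fix $M$ so that this is at most $-1$. As $\eta\ll C^{-1/2}$, the subspace $U$ of Theorem~\ref{thm:sub} is proper when $C$ is large. So $(x,y)$ is a zero of a non-zero binary form with integer coefficients bounded by $t^{O(1)}$. This forces $Q\le t^{O(1)}$, a contradiction for large $C$.
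\end{proof}

With $e=1$ this gives the optimal exponent $1/(d-2)$ for $x^d-(t^d-1)y^d=q$ and for $x^d-t^{d-1}xy^{d-1}-y^d=q$, in every degree $d\ge3$.

\end{document}
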